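\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Rop}{\operatorname{Rop}}
\newcommand{\Len}{\operatorname{Len}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}

\title{Linear ropelength and lattice layouts\\ of links and link-diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that the ropelength of a non-trivial knot is at most a constant multiple of its crossing number. More generally, a link that has a projection with $n$ multi-crossings, each of order at most $d$ and together involving every component, can be tied on the cubic lattice inside a cube of side $O(d^{1/2}n^{1/3})$. The resulting length bound $O(d^{3/2}n)$ is optimal in both parameters. We also show that a link of arc index $\alpha$ has ropelength $O(\alpha^{3/2})$, and that this exponent cannot be lowered. The proofs decompose a link-diagram along closed curves, in a way that generalises the connected sum, and lay out the pieces by means of a sorting procedure for lattice braids.
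\end{abstract}

\noindent{\bf Keywords:} knots, links, ropelength, crossing number, arc index, lattice knots, planar separators.

\section{Introduction}

How much rope is needed to tie a given knot is one of the basic questions of geometric knot theory; see~\cite{CKS02} for the foundations. Much of the work on it compares the \emph{ropelength} $\Rop(K)$ with the crossing number $\Cr(K)$. Buck and Simon~\cite{BS} proved that $\Rop(K)=\Omega(\Cr(K)^{3/4})$, and certain torus knots attain this order~\cite{CKS98,DE}. Other families require length $\Omega(\Cr(K))$~\cite{DET}, and Diao~\cite{Diao} showed that all alternating knots do.

The upper bounds have never matched these results. The first ones were quadratic in the crossing number~\cite{CKS02,CFM}. Diao, Ernst and Yu~\cite{DEY} lowered the exponent to $3/2$, and Diao, Ernst, Por and Ziegler~\cite{DEPZ} obtained $O(\Cr(K)\log^5\Cr(K))$, which is the best general bound known to us. A linear bound holds for special classes, such as Conway algebraic knots~\cite{DEZ}. It has been conjectured to hold for all knots, and to our knowledge this has remained open.

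In this paper we prove the conjecture, in a stronger form that also bounds the space occupied by the rope. To describe the results we need a few notions. A \emph{lattice link} is a link made of edges of the cubic lattice $\mathbb{Z}^3$. The least number of edges in a lattice link of type $L$ is denoted by $\Len(L)$, and $\Rop(L)\leq 2\Len(L)$. A \emph{multi-crossing of order $j$} is a point of a projection through which $j$ strands pass, at $j$ different heights~\cite{Adams}. Ordinary crossings have order two. The \emph{arc index} $\alpha(L)$ is the least size of a grid diagram of $L$.

Our main result (Theorem~\ref{thm:main}) concerns a link with a projection that has $n$ multi-crossings of order at most $d$, every component passing through one of them. We show that the link has a lattice representative inside a cube of side
\[
O\big(d^{1/2}n^{1/3}\big).
\]
Taking $d=2$ gives, for every link without split trivial components,
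\[
\Rop(L)=O(\Cr(L))
\]
(see Corollary~\ref{cor:linear}). Together with the known lower bounds, this determines up to a constant factor the ropelength of every alternating knot, and of almost every prime knot (see Corollary~\ref{cor:typical}).

Our second result (Theorem~\ref{thm:arc}) is the bound $\Rop(L)=O(\alpha(L)^{3/2})$. The earlier bound in terms of the arc index, due to Cantarella, Faber and Mullikin~\cite{CFM}, is quadratic. The following table summarises the estimates. None of the new ones can be improved by more than a constant factor (see Corollary~\ref{cor:typical} and Proposition~\ref{prop:sharp}).
\begin{center}
\begin{tabular}{c|c|c|c}
Parameter & Earlier length & New length & Side of the cube\\
\hline\\[-1em]
Crossing number $n$ & $n\log^5 n$ & $n$ & $n^{1/3}$\\
Arc index $\alpha$ & $\alpha^2$ & $\alpha^{3/2}$ & $\alpha^{1/2}$\\
$n$ multi-crossings of order $\leq d$ & $d^2n\log^5(dn)$ & $d^{3/2}n$ & $d^{1/2}n^{1/3}$
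\end{tabular}
\end{center}

The decomposition in our proof resembles the structure theorem of Ru\'e, Thilikos and Velona~\cite{RTV} for $K_4$-minor-free links. They cut a diagram along its 2-edge-cuts, read each cut as a connected sum, and conclude that the link is determined by a tree of standard pieces. We cut an arbitrary diagram along closed curves that may meet many edges. Each cut is again a sum, and the link again depends only on the pieces and on how they are paired. In particular, it does not depend on the route in space of the bundle of strands that joins two pieces. This reduces the problem to two tasks. The first is to lay out a piece with $k$ strands in a cube of side $O(\sqrt{k})$ without changing its type. The second is to pack the pieces. A planar diagram with $n$ crossings has cuts of size $O(\sqrt n)$, so the bundles are much thinner than a cube of volume $n$, and the space that they waste is summable over all scales.

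Several ingredients have predecessors. Planar separators were applied to ropelength in~\cite{DEPZ}. The recursion on boxes of bounded aspect ratio, and the insertion of new grid planes to make room for wires, come from the circuit layouts of Leiserson~\cite{Leiserson} and Valiant~\cite{Valiant}; see~\cite{LR} for three dimensions. Balancing the boundary of a piece along with its interior goes back to Frederickson~\cite{Fred}. The exponent $3/2$ is that of Kolmogorov and Barzdin~\cite{KB} for abstract graphs, and our sorting procedure is in the spirit of sorting on a mesh~\cite{TK}. The works on circuits, graphs and sorting do not control the isotopy class of the wires, which is the main issue here.

\paragraph{Structure of the paper.} Section~\ref{sec:prelim} collects the definitions and the known results that we use. The decomposition of link-diagrams is proved in Section~\ref{sec:structure}. In Section~\ref{sec:braids} we construct lattice braids and deduce the bound for the arc index. Section~\ref{sec:join} shows how to join two pieces, and Section~\ref{sec:main} contains the main theorem and its consequences. Section~\ref{sec:open} lists some open problems.

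\paragraph{Note.} All implied constants are absolute. They are large, and we have not tried to optimise them.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graph-theoretic preliminaries}

A \emph{plane graph} is a finite graph embedded in the oriented sphere $\mathbb{S}^2$. It may be disconnected and may have loops and multiple edges, but it has no isolated vertices. When convenient we draw the vertices as small discs.

A plane graph with $e\geq1$ edges is a subcomplex of a simplicial triangulation of $\mathbb{S}^2$ with $O(e)$ vertices, in which each of its edges is divided into four. To see this, add edges until the graph is connected and take the second barycentric subdivision. We use the following separator theorem.

\begin{theorem}[Miller~\cite{Miller}]\label{thm:miller}
Let a simplicial triangulation of $\mathbb{S}^2$ have $\nu$ vertices, carrying non-negative weights. Then it has a simple cycle with at most $\sqrt{8\nu}$ vertices such that each of the two open discs bounded by the cycle contains at most two thirds of the total weight.
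\end{theorem}

\subsection{Preliminaries for knots and links}

We work with piecewise linear objects in $\mathbb{S}^3=\R^3\cup\{\infty\}$ and consider links up to ambient isotopy. The ropelength $\Rop(L)$ is the infimum of the lengths of the $C^{1,1}$ representatives of $L$ that have an embedded normal tube of radius one. Doubling a lattice link and rounding its corners shows that $\Rop(L)\leq2\Len(L)$. Conversely, $\Len(L)=O(\Rop(L))$~\cite{DEJ}.

\paragraph{Layered tangles.}
A tangle diagram in a disc is \emph{layered} if it consists of arcs without self-crossings, which can be ordered so that each arc passes over all the later ones. Each arc can then be placed at a height of its own. Hence a layered tangle is determined, up to isotopy, by the pairing of its endpoints and the order of its arcs. Multi-crossings and tangles without crossings are layered.

\paragraph{Spatial graphs and their sums.}
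A \emph{spatial graph} consists of finitely many disjoint balls in $\mathbb{S}^3$, its \emph{vertices}, together with disjoint arcs and closed curves. The closed curves miss the balls, and the arcs meet them exactly in their endpoints, called \emph{ports}. The ports of each vertex are numbered, and the boundary of the vertex carries an arc, its \emph{spine}, that runs from the first port to the last and visits all of them in order. We identify spatial graphs that differ by an orientation-preserving homeomorphism of $\mathbb{S}^3$ respecting these data. A spatial graph without vertices is a link.

Let $v_1$ and $v_2$ be vertices of spatial graphs $\Gamma_1$ and $\Gamma_2$, both with $k$ ports. Remove the interiors of the two balls. Glue the boundary spheres by an orientation-reversing homeomorphism that takes spine to spine and port $i$ to port $k+1-i$. The result is the \emph{sum} of $\Gamma_1$ and $\Gamma_2$ along $v_1$ and $v_2$. The complement of a spine in its sphere is a disc, so the gluing map is unique up to isotopy and the sum is well defined. For $k=2$ this is the connected sum. We regard the split union as a sum as well, taken along no vertices.

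\paragraph{Grid presentations.}
A \emph{grid presentation} consists of horizontal segments in the plane, called \emph{bars}, with distinct ordinates, and of vertical segments with distinct abscissae. Both ends of each vertical segment lie on bars, and each bar runs from the leftmost to the rightmost end that it contains. Some of the bars that contain exactly two ends are declared to be \emph{joints}.

Place the bars in the plane $z=0$ and the vertical segments in the plane $z=1$, and connect them by segments parallel to the $z$-axis over the ends. Thicken each bar that is not a joint to a thin ball in $z\leq0$, whose spine is the bar, oriented from left to right. This gives a spatial graph. If all bars are joints, we have a grid diagram of a link $L$, and $\alpha(L)$ is the least number of vertical segments in such a diagram~\cite{Cromwell}.

\subsection{Geometric tools for lattice layouts}

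\paragraph{Configurations.}
A \emph{configuration} is a sequence $p=(p_1,\dots,p_k)$ of distinct points $p_i=(x_i,y_i)$ of the plane. We call $i$ the \emph{label} of $p_i$. A path of configurations has a \emph{trace}, the braid obtained by using time as the third coordinate. Homotopic paths have isotopic traces.

Given a small $\varepsilon>0$, put $\ell(x,y)=x+\varepsilon y$. We use two spaces of configurations:
\begin{align*}
\cX&=\{p:\ x_1\leq x_2\leq\dots\leq x_k\},\\
\Omega&=\{p:\ \text{if $i<j$ and $\ell(p_i)=\ell(p_j)$, then $y_i>y_j$}\}.
\end{align*}
Note that $\Omega$ contains every configuration whose values of $\ell$ are distinct, in whatever order.

\begin{lemma}\label{lem:simply}
The spaces $\cX$ and $\Omega$ are path-connected and simply connected, and $\cX\subseteq\Omega$.
\end{lemma}
\begin{proof}
Adding $(ti,0)$ to each $p_i$, with $t>0$, moves $\cX$ into its convex subset $\{x_1<\dots<x_k\}$. This proves the claim for $\cX$.

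Let $u=(-\varepsilon,1)$. Then $p\in\Omega$ if and only if no difference $p_j-p_i$ with $i<j$ is a non-negative multiple of $u$. This shows that $\cX\subseteq\Omega$. The condition is preserved when we subtract $tiu$ from each $p_i$, with $t\geq0$. For large $t$, this moves any compact subset of $\Omega$ into the convex subset $\{y_1>\dots>y_k\}$.
\end{proof}

Each $p\in\cX$ has a \emph{spine}, an arc through its points that is defined up to isotopy. If $x_1<\dots<x_k$, it is any arc through the points along which $x$ increases. In general we transport this arc to $p$ along a path in $\cX$, and by Lemma~\ref{lem:simply} the choice of path does not matter. If the points are in lexicographic order, the spine is the polygonal arc $p_1p_2\cdots p_k$.

A homeomorphism is \emph{monotone} if it acts on each coordinate separately by an increasing function. Spines are carried to spines by paths in $\cX$ and by monotone maps. They are also carried to spines by the reflection $x\mapsto-x$, provided that the labels are reversed.

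\paragraph{Layouts.}
The following objects are our substitute for lattice links in the presence of vertices.

\begin{definition}
A \emph{layout} consists of disjoint arcs and closed curves in $\R^3$, each made of finitely many axis-parallel segments, and of disjoint horizontal axis-parallel rectangles, called \emph{sockets}. The closed curves miss the sockets. The arcs meet the sockets exactly in their endpoints, which are interior points of the sockets and are approached from above. The endpoints in each socket are numbered so that they form a configuration in $\cX$.
\end{definition}

A layout represents a spatial graph, whose vertices are thin boxes having the sockets as top faces, with the spines just defined. The layout \emph{fits} $(a_1,a_2,a_3)$ if the endpoints of its segments and the corners of its sockets use at most $a_j$ distinct values of the $j$-th coordinate, for $j=1,2,3$. It has \emph{gauge at most $g$} if the ports of each socket use at most $g$ values of $x$ and at most $g$ values of $y$.

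Monotone maps of $\R^3$ change none of these data. In particular, suppose that a link $L$ has a layout that fits $(s,s,s)$. Then $L$ has a lattice representative in the cube $[1,s]^3$. It visits each lattice point at most once, so $\Len(L)\leq s^3$.

\section{Structure of link-diagrams}\label{sec:structure}

Cutting a diagram creates vertices of large degree, and multi-crossings lead to bands of parallel strands. The next definition allows for both.

\begin{definition}
A \emph{$d$-diagram} $D$ is a plane graph with the following additional data. Each edge has a multiplicity between $1$ and $2d$, and stands for that many parallel \emph{strands}. Each vertex is a \emph{tile} or a \emph{terminal}. A tile has degree at most four, multiplicities being ignored, and carries a layered tangle that joins the strands ending at it. A terminal has arbitrary degree and a distinguished half-edge, from which its strands are numbered clockwise.
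\end{definition}

We write $m(D)$ for the number of tiles, $k(D)$ for the number of half-edges at terminals, and $e(D)$ for the number of edges, always ignoring multiplicities. Thus $2e(D)\leq4m(D)+k(D)$.

The diagram defines a spatial graph $\Gamma(D)$, which lies in $\mathbb{S}^2$ away from the vertices of $D$. The tiles are filled with their tangles, and the terminals become small balls whose spines lie in $\mathbb{S}^2$. An ordinary link-diagram in which every component meets a crossing is a $2$-diagram without terminals.

\begin{lemma}\label{lem:bundle}
Suppose that $L$ has a projection with $n\geq1$ multi-crossings of order at most $d$, and that every component passes through one of them. Then $L=\Gamma(D)$ for a $d$-diagram $D$ with no terminals and at most $26n$ tiles.
\end{lemma}
\begin{proof}
The projection is a plane graph with $n$ vertices, each of degree at most $2d$. Mark the vertices and three further points off the projection. Call a loop \emph{trivial} if it bounds a disc with no marked point in its interior. The other edges fall into at most $3(n+3)-6$ isotopy classes, since this is the number of arcs in an ideal triangulation of the marked sphere. Enlarge the disc of each vertex $v$ so that it contains the trivial loops at $v$ and the discs that they bound. The edges of each class now form a band of at most $2d$ parallel strands. Let $b_v$ be the number of band ends at $v$, and put $c_v=\max(b_v,1)$. Then $\sum_vc_v\leq7n+6$.

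The annulus between the original and the enlarged disc of $v$ contains no crossings. Cut it alongside the first strand of each band end; if $b_v=0$, cut it once, outside all the loops. This gives $c_v$ sectors, which we take as tiles of degree at most two. In a collar of the original disc, the strands coming from the sectors form $c_v$ consecutive groups. Merge adjacent groups, two at a time, by $c_v-1$ tiles of degree three without crossings. The resulting single edge ends at a tile of degree one that carries the multi-crossing. Every edge has at most $2d$ strands, and there are $2\sum_vc_v\leq26n$ tiles.
\end{proof}

The next lemma extends the correspondence between 2-edge-cuts and connected sums used in~\cite{RTV}.

\begin{lemma}\label{lem:cut}
Let $\gamma$ be a simple closed curve that avoids the vertices of a $d$-diagram $D$ and is transverse to its edges. Let $D'$ and $D''$ be obtained by collapsing one or the other side of $\gamma$ to a terminal, which is discarded if it is isolated. Number both new terminals from a common point of $\gamma$ off $D$. Then $\Gamma(D)$ is the sum of $\Gamma(D')$ and $\Gamma(D'')$ along the new terminals.
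\end{lemma}
\begin{proof}
Take a sphere that meets $\mathbb{S}^2$ in $\gamma$ and meets $\Gamma(D)$ only in points of $\gamma$. It bounds two balls. Regarding either ball as a vertex, with its spine in $\gamma$, gives $\Gamma(D')$ or $\Gamma(D'')$. The two clockwise numberings are opposite, as the definition of the sum requires. If $\gamma$ misses $D$, the sphere splits $\Gamma(D)$.
\end{proof}

\begin{lemma}\label{lem:grid}
For every $d$-diagram $D$, the spatial graph $\Gamma(D)$ has a grid presentation with at most $8d\,e(D)$ vertical segments.
\end{lemma}
\begin{proof}
Replace the edges by their strands, of which there are at most $2d\,e(D)$. Choose a tree in $\mathbb{S}^2$ that spans the vertices, made of strands and, if $D$ is disconnected, of auxiliary arcs disjoint from the strands. Let $U$ be a thin neighbourhood of the tree and the vertex discs. Then $U$ is a disc, and $\partial U$ crosses each strand at most twice. The curve $\partial U$ runs alongside every corner of every vertex. Push it so that it touches each vertex disc along one small arc; at a terminal, do this in the corner before the first strand.

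Map $U$ to the upper half-plane, preserving orientation, so that the vertex discs become thin rectangles standing on the $x$-axis, with all strands attached to their top sides. The axis cuts each strand into at most three arcs. The arcs in each half-plane are disjoint, so they can be drawn as disjoint rectangular arches. Each strand then has at most four vertical segments.

Inside the rectangle of a tile, draw each arc of its tangle as an arch hanging from the top side, prolonging two existing vertical segments. Let an arch hang deeper when its arc is higher in the layering. At every crossing a vertical segment of the deeper arch passes over the bar of the shallower one, so we obtain the right layered tangle. Replace the rectangle of a terminal by the part of its top side between the first and the last strand, and perturb all bars to distinct ordinates.

The only crossings are those inside the tiles. At each terminal all vertical segments leave on the same side of the bar, in the prescribed order. Lifting them to $z=1$ therefore amounts to turning the vertex about its bar, and the grid presentation represents $\Gamma(D)$.
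\end{proof}

We can now prove the decomposition theorem. It measures a diagram by a weight in which half-edges at terminals count more than tiles.

\begin{theorem}\label{thm:split}
There is a constant $\kappa$ with the following property. Let $N\geq1$, and let $D$ be a $d$-diagram with $m(D)+N^{2/5}k(D)\leq N$. Then there are $d$-diagrams $D_1,D_2,\Theta$, possibly empty, and numbers $s_1,s_2\in[\frac13,\frac23]$ with $s_1+s_2=1$, such that
\begin{enumerate}
\item $\Gamma(D)$ is obtained from $\Gamma(\Theta)$ by a sum with $\Gamma(D_1)$ followed by a sum with $\Gamma(D_2)$;
\item $m(D_i)+N^{2/5}k(D_i)\leq s_iN+\kappa N^{9/10}$ for $i=1,2$;
\item $e(\Theta)\leq\kappa N^{3/5}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $D$ is not empty. Since $e(D)\leq2N$, the graph $D$ is a subcomplex of a triangulation with $O(N)$ vertices, in which each edge of $D$ is divided into four. For a half-edge at a terminal, call the first subdivision vertex along it its \emph{marker}. Distinct half-edges have distinct markers. Give weight $1$ to the tiles, weight $N^{2/5}$ to the markers, and weight $0$ to all other vertices. The total weight is at most $N$.

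Theorem~\ref{thm:miller} gives a cycle $Z$ with $|Z|=O(\sqrt N)$ vertices, whose open sides have weights $w_1,w_2\leq\frac23N$ with $w_1+w_2\leq N$. Choose $s_1,s_2$ as in the statement with $w_i\leq s_iN$. Remove a thin annular neighbourhood of $Z$, and let $\Delta_1,\Delta_2$ be the two remaining discs. Let $D_i$ be obtained from $D$ by collapsing the complement of $\Delta_i$, and let $\Theta$ be obtained by collapsing $\Delta_1$ and $\Delta_2$. Two applications of Lemma~\ref{lem:cut} give the first assertion.

A half-edge at a terminal of $D_i$ either belongs to a terminal of $D$ in $\Delta_i$, or corresponds to a point of $D\cap\partial\Delta_i$. Each such point arises from an edge of the triangulation that lies in $D$ and leaves a vertex of $Z$ towards side $i$. The vertices of $Z$ that are not terminals account for at most $4|Z|$ of these points. In all remaining cases we have a half-edge at a terminal of $D$, and its marker lies on $Z$ or on the open side $i$. So $k(D_i)$ exceeds the number of markers on the open side $i$ by at most $5|Z|$. Hence
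\[
m(D_i)+N^{2/5}k(D_i)\leq w_i+5N^{2/5}|Z|\leq s_iN+O(N^{9/10}).
\]
Finally, the edges of $\Theta$ end at vertices of $D$ on $Z$ or at points of $\partial\Delta_1\cup\partial\Delta_2$. Therefore
\[
2e(\Theta)\leq4|Z|+k(D)+k(D_1)+k(D_2)\leq2k(D)+14|Z|,
\]
which is $O(N^{3/5})$ because $k(D)\leq N^{3/5}$.
\end{proof}

\section{Layouts of braids and grid presentations}\label{sec:braids}

\subsection{Lattice braids}

Throughout this subsection $w$ is a power of two, $Q_w=\{0,\dots,4w-1\}^2$, and $0<\varepsilon<1/(4w)$. Thus $\ell$ orders the points of $Q_w$ lexicographically. A \emph{column} is a line on which $x$ is constant.

A path between two configurations in $Q_w$ is \emph{realised in height $h$} if its trace in $\R^2\times[0,h]$ is isotopic, with endpoints fixed, to a union of disjoint lattice paths in $[0,4w-1]^2\times[0,h]$ that meet the planes $z=0$ and $z=h$ only at their ends. Heights add under concatenation.

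An \emph{$x$-slide} is the straight-line path between two configurations in $Q_w$, in which every point keeps its ordinate and points with the same ordinate keep their order. A \emph{$y$-slide} is defined in the same way.

\begin{lemma}\label{lem:slide}
Every slide is realised in height $5w$.
\end{lemma}
\begin{proof}
Consider an $x$-slide, and treat each plane $y=\mathrm{const}$ separately. It contains at most $4w$ strands. We move them one at a time, at heights $1,2,\dots$. First come the strands that go to the right, starting with the rightmost, and then those that go to the left, starting with the leftmost. Since the order of the points is preserved, no strand meets another. We obtain disjoint arcs in a plane strip with the same ends as the straight ones, and they are isotopic to the straight ones within the strip. The same argument applies to a $y$-slide.
\end{proof}

\begin{lemma}\label{lem:repack}
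Let $p,q$ be configurations in $Q_w$ whose labels are ordered in the same way by $\ell$. Suppose that the numbers of columns occupied by $p$ and by $q$ add up to at most $4w$. Then $p$ can be joined to $q$ by an $x$-slide, a $y$-slide and an $x$-slide, during which the order given by $\ell$ never changes. The ordinates remain within the range spanned by those of $p$ and $q$.
\end{lemma}
\begin{proof}
List the labels in the order of $\ell$, and cut the list wherever the column changes in $p$ or in $q$. This gives fewer than $4w$ runs, which we number $0,1,\dots$. Define $p'$ and $q'$ by moving the points of run $r$, in $p$ and in $q$ respectively, horizontally to the column $x=r$. The configurations $p,p',q',q$ have the same lexicographic order, so consecutive ones differ by slides. Since $\ell$ is linear, its order is preserved along the straight-line paths.
\end{proof}

A configuration on $\{0,\dots,w-1\}^2$ with labels $0,\dots,w^2-1$ is \emph{sorted} if the point $(a,b)$ has label $aw+b$.

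\begin{lemma}\label{lem:sort}
Every configuration of $w^2$ points on $\{0,\dots,w-1\}^2$ is joined to the sorted one by a path in $\Omega\cap([0,4w-1]^2)^{w^2}$ that is realised in height $100w$.
\end{lemma}
\begin{proof}
We use induction on $w$, the case $w=1$ being trivial. Divide the labels into four consecutive intervals of equal length, and give them the \emph{colours} $c=0,1,2,3$. To stay in $\Omega$, we must check that whenever two points have the same value of $\ell$, the one with the larger label has the smaller ordinate. We perform the following steps.
\begin{enumerate}
\item Move each point $(a,b)$ of colour $c$ to $(4a+c,b)$. This is an $x$-slide. Points from different columns stay at least one apart in $x$, so their values of $\ell$ differ. For points $(a,b)$ and $(a,b')$ of colours $c$ and $c'$, the difference of these values at time $t$ is $t(c-c')+\varepsilon(b-b')$. It can vanish only if the point of larger colour has the smaller ordinate.

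\item Add $(3-c)w$ to the ordinates of colour $c$. Each column has a single colour, so this is a $y$-slide and the order of $\ell$ does not change. The colours now lie in four disjoint horizontal bands, with larger colours lower down.

\item Apply Lemma~\ref{lem:repack} inside each band, simultaneously. Bring colour $c$ to the full $\frac w2\times\frac w2$ block whose lower left corner is $(0,(3-c)w)$ if $c$ is even, and $(2w,(3-c)w)$ if $c$ is odd. The lemma applies because each colour occupies at most $w$ columns. Points of one colour keep distinct values of $\ell$, and points of different colours are separated by the bands in the required way.

\item Subtract $w$ from the ordinates of colours $0$ and $2$. Each block now lies at the lower left corner of a quadrant of $Q_w$, and each quadrant is a translate of $Q_{w/2}$. Colours $0$ and $1$ occupy the upper left and upper right quadrants, and colours $2$ and $3$ the lower left and lower right ones.

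\item Sort the four blocks simultaneously by induction, each in its own quadrant.

\item Translate the block of colour $c$ horizontally so that its first column is $x=cw/2$. The labels are now in lexicographic order and occupy $2w$ columns.

\item Use Lemma~\ref{lem:repack} to reach the sorted configuration.
\end{enumerate}
During steps 4 to 6, colours $0$ and $1$ have larger ordinates than colours $2$ and $3$. Moreover, colour $0$ stays at least one unit to the left of colour $1$, and colour $2$ at least one unit to the left of colour $3$. Hence the whole path lies in $\Omega$.

Apart from step 5 we have used ten slides. By Lemma~\ref{lem:slide}, the total height is at most $50w+100(w/2)=100w$.
\end{proof}

\begin{proposition}\label{prop:braid}
Let $p,q$ be configurations of $k$ points in $\{0,\dots,w-1\}^2$. Every path in $\Omega$ from $p$ to $q$ is realised in height $200w$.
\end{proposition}
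\begin{proof}
Fill the free positions of $p$ and of $q$ with additional points, labelled after the given ones. Sort the first configuration by Lemma~\ref{lem:sort}, follow the sorting of the second one backwards, and delete the additional strands. This realises one path in $\Omega$ from $p$ to $q$. All such paths are homotopic by Lemma~\ref{lem:simply}.
\end{proof}

\subsection{Grid presentations}

\begin{proposition}\label{prop:gridlayout}
A spatial graph that has a grid presentation with $\alpha\geq1$ vertical segments has a layout of gauge at most $t$ that fits $(t,t,t)$, where $t=O(\sqrt\alpha)$.
\end{proposition}
\begin{proof}
Let $w$ be the least power of two with $w^2\geq8\alpha$. For $0\leq r<w^2$, call $(\lfloor r/w\rfloor,\ r\bmod w)$ \emph{position $r$}.

Tilt the bars slightly, so that $y$ decreases from left to right along each of them. Label the $2\alpha$ ends of the vertical segments in order of decreasing ordinate. They form a configuration $P$, and the ends on each bar are a block of consecutive labels. Choose $\varepsilon<1/(4w)$ so small that the vertical segments have disjoint ranges of $\ell$. We move $P$ in two ways.

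First, let $q^+$ be obtained by placing the points at positions $0,\dots,2\alpha-1$ in the order of $\ell$. The straight-line path from $P$ to $q^+$ preserves this order, so it lies in $\Omega$. Along it, the segments that join the two ends of each former vertical segment keep disjoint ranges of $\ell$. Since $w$ is even, they become edges of the lattice.

Next, treat the blocks in order. For a block of $j$ labels, let $j'<2j$ be the least power of two with $j'\geq j$. Reserve for it $j'$ consecutive positions, beginning at the first multiple of $j'$ after all positions reserved so far, and place its points at the first $j$ of them. In total we pass fewer than $4\cdot2\alpha\leq w^2$ positions. Call the resulting configuration $q^-$. The positions reserved for a block form a part of one column or a union of full columns, and so they form a lattice rectangle.

Move $P$ along a straight line to the configuration with points $(i,-i)$, and then along a straight line to $q^-$. On the first part the ordinates decrease strictly with the label, and on the second part $\ell$ increases strictly with the label. So the path lies in $\Omega$, and the polygonal arcs through the blocks remain embedded and disjoint. At the end each of these arcs is the spine of its block and lies in the corresponding rectangle. Each joint has become an edge of the lattice.

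Apply the isotopy from $P$ to $q^+$ to the plane of the vertical segments, and the isotopy from $P$ to $q^-$ to the plane of the bars. The spatial graph now consists of the trace of a path in $\Omega$ from $q^-$ to $q^+$, with lattice edges on top, and with lattice edges and vertices at the bottom. Replace the trace by the lattice paths of Proposition~\ref{prop:braid}. As sockets take the rectangles of the vertices, enlarged by $\frac13$ on every side. They are disjoint neighbourhoods of the spines and miss the joints. The resulting layout has gauge at most $w$ and fits $(201w,201w,201w)$.
\end{proof}

For a grid diagram of a link there are no sockets, and we obtain our bound for the arc index.

\begin{theorem}\label{thm:arc}
Every link $L$ has a lattice representative in a cube of side $O(\alpha(L)^{1/2})$. In particular, $\Rop(L)=O(\alpha(L)^{3/2})$.
\end{theorem}

Since $\alpha(L)\leq\Cr(L)+2$ for non-split links~\cite{BP}, this already contains the bound of~\cite{DEY}. Combining Proposition~\ref{prop:gridlayout} with Lemma~\ref{lem:grid} gives the estimate that we need for small pieces.

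\begin{corollary}\label{cor:small}
There is a constant $C_1\geq1$ such that, for every $d$-diagram $D$, the spatial graph $\Gamma(D)$ has a layout of gauge at most $t$ that fits $(t,t,t)$, where $t=C_1\sqrt{d\,e(D)}$.
\end{corollary}

\section{The joining argument}\label{sec:join}

In this section we realise a sum of two layouts. The two sockets involved may lie deep inside the layouts, and we reach them through the gaps between the coordinates already in use.

A \emph{bundle} of gauge $g$ is a family of parallel segments through the points of a $g\times g$ product grid. An \emph{elbow} turns a bundle through a right angle. It is the product of $g$ nested L-shaped paths in a coordinate plane with $g$ values of the remaining coordinate. It requires $g$ new coordinate values, those of the outgoing legs, and these can be chosen as close together as we wish.

An elbow lies in a \emph{tube}, the product of an L-shaped strip and an interval. The tube can be parametrised as (rectangle)${}\times[0,1]$, so that the strands are fibres and the map between its two ends is a quarter turn about the remaining axis, composed with a monotone map. Two opposite elbows form a \emph{jog}. A jog displaces the bundle sideways and keeps its direction, and the map between its ends is monotone.

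\begin{proposition}\label{prop:join}
There is a constant $C_2$ with the following property. Let $g\geq1$, and let $\Gamma_1,\Gamma_2$ have layouts of gauge at most $g$ that fit $(a_1',a_2,a_3)$ and $(a_1'',a_2,a_3)$. Then every sum of $\Gamma_1$ and $\Gamma_2$ has a layout of gauge at most $g$ that fits
\[
(a_1'+a_1''+C_2g,\ a_2+C_2g,\ a_3+C_2g).
\]
The same holds with the second or third coordinate in the role of the first.
\end{proposition}
\begin{proof}
We may assume that $g$ is an integer. Using monotone maps, place the layouts on opposite sides of a plane $\Pi$ perpendicular to the distinguished axis, with $\Gamma_1$ on the side of the smaller values. Do this so that they share the values of the two other coordinates. For a split union we are done.

Otherwise, let $R_1,R_2$ be the sockets along which the sum is taken, at heights $z_1,z_2$. Let $\delta$ be much smaller than all gaps between the coordinate values in use, including that of $\Pi$. The open box of depth $3\delta$ under $R_i$ contains no part of the layouts, because a vertical segment entering it would touch $R_i$ from below. Extend the ports of $R_i$ to a $g\times g$ grid inside $R_i$. We route whole bundles, and at the end keep only the strands that start at ports.

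\emph{The route.} Choose an interior point of $R_i$ whose coordinates are new and larger than those of the grid. Prolong the strands downwards from $R_i$. Within depth $\delta$, a jog in the $x$-direction and a jog in the $y$-direction turn them into an arbitrarily thin bundle, which points downwards and lies under the chosen point.

Connect the two thin bundles as follows. From the first, go down to height $z_1-2\delta$, and then in the direction $-x$ until the bounding box of the two layouts has been left behind. Go up to a height above the box, and pass over it in the direction $+x$, with a jog in the $y$-direction on the way. Beyond the box go down to height $z_2-2\delta$. Return in the direction $-x$ to the point under the second bundle, and go up.

The two horizontal parts of this route that enter the box have new values of both $y$ and $z$, so they miss all segments and all sockets. For each of the three possible directions of $\Pi$, the route is a simple arc that crosses $\Pi$ exactly once. A sufficiently thin bundle can therefore follow it, using a bounded number of elbows.

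\emph{Matching the ports.} Apart from the jogs, all elbows turn about the $y$-axis, and together they reverse the direction of travel. So the bundle arrives under $R_2$ carrying the ports of $R_1$ transformed by a monotone map and the reflection $x\mapsto-x$. After reversing the labels, this is a configuration in $\cX$, and the spine of $R_1$ has been carried to its spine.

The ports of $R_2$ also form a configuration in $\cX$. Up to monotone maps, both configurations lie in $\{0,\dots,w-1\}^2$, where $w$ is a power of two with $g\leq w<2g$. Join them by a path in $\cX\subseteq\Omega$, and realise it by Proposition~\ref{prop:braid}. Shrink this braid by a monotone map and insert it in the last vertical part of the route. Then delete the two sockets. We have used $O(g)$ new values of each coordinate, and the other sockets are untouched.

\emph{The type of the result.} The new strands are fibres of an embedded tube from $R_1$ to $R_2$. The tube misses the rest of the two layouts and meets $\Pi$ in a single cross-section. It carries the spine of $R_1$ to that of $R_2$, and port $i$ to port $k+1-i$, where $k$ is the number of ports.

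The sphere $\Pi\cup\{\infty\}$ bounds two balls $H_1\supseteq\Gamma_1$ and $H_2\supseteq\Gamma_2$. Consider $\Gamma_1$ alone. Slide its vertex at $R_1$ along the tube, dragging the strands behind it, until its top face lies in $\Pi$. Then inflate the vertex until it fills $H_2$. These moves do not change $\Gamma_1$. They show that the part of the new layout in $H_1$ is $\Gamma_1$ with the interior of this vertex removed. The same holds for $\Gamma_2$ and $H_2$. The two spines agree on $\Pi$ and are numbered in opposite ways, so the new layout represents the required sum.
\end{proof}

\section{Layouts of link-diagrams}\label{sec:main}

\subsection{The recursive construction}

The inductive statement must allow boxes of different shapes, since the two parts in Theorem~\ref{thm:split} need not have equal weights.

\begin{proposition}\label{prop:induction}
There are constants $A,B,G$ such that the following holds with
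\[
f(N)=A\,N\exp\big(B(1-N^{-1/30})\big).
\]
Let $N\geq1$, and let $D$ be a $d$-diagram with $m(D)+N^{2/5}k(D)\leq N$. Let $a_1,a_2,a_3$ be positive numbers with $\max_ja_j\leq3\min_ja_j$ and $a_1a_2a_3\geq d^{3/2}f(N)$. Then $\Gamma(D)$ has a layout of gauge at most $Gd^{1/2}N^{3/10}$ that fits $(a_1,a_2,a_3)$.
\end{proposition}
\begin{proof}
Choose $N_0\geq3$ such that $\kappa N^{9/10}\leq N/12$ for all $N\geq N_0$, and put
\[
G=C_1\max\big(\sqrt\kappa,\sqrt{2N_0}\big),\qquad
A=9\big(10(2C_2+1)G\big)^3,\qquad
B=\frac{1+3\kappa}{(4/3)^{1/30}-1}.
\]
Write $g=Gd^{1/2}N^{3/10}$ and $\eta=\frac1{10}N^{-1/30}$. We have $9(\min_ja_j)^3\geq a_1a_2a_3\geq Ad^{3/2}N$, and therefore
\begin{equation}\label{eq:room}
(2C_2+1)g\leq\eta\,a_j\qquad(j=1,2,3).
\end{equation}
If $N<N_0$, then $e(D)\leq2N_0$. Corollary~\ref{cor:small} gives a layout of gauge at most $g$ that fits $(g,g,g)$, and this suffices by~\eqref{eq:room}.

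Let $N\geq N_0$, and assume the statement for all parameters between $1$ and $\frac34N$. Apply Theorem~\ref{thm:split}, and put $N_i=s_iN+\kappa N^{9/10}$. Then $1\leq N_i\leq\frac34N$ and $m(D_i)+N_i^{2/5}k(D_i)\leq N_i$.

Proposition~\ref{prop:join} treats the three coordinates alike, so we may suppose that $a_1$ is the largest side. Assign to $D_i$ the box
\[
\big(s_i(1-\eta)a_1,\ (1-\eta)a_2,\ (1-\eta)a_3\big).
\]
All its sides lie between $\frac13(1-\eta)a_1$ and $(1-\eta)a_1$. To check its volume, note that $N_i/(s_iN)\leq1+3\kappa N^{-1/10}\leq\exp(3\kappa N^{-1/30})$. Hence
\[
\frac{f(N_i)}{s_if(N)}
\leq\exp\Big(\big(3\kappa-B((4/3)^{1/30}-1)\big)N^{-1/30}\Big)
=e^{-10\eta}\leq(1-\eta)^3.
\]
So the box has volume at least $d^{3/2}f(N_i)$. By induction, $\Gamma(D_i)$ has a layout of gauge at most $g$ that fits it.

Since $e(\Theta)\leq\kappa N^{3/5}$, Corollary~\ref{cor:small} gives a layout of $\Gamma(\Theta)$ of gauge at most $g$ that fits $(g,g,g)$. Join it to the layout of $\Gamma(D_1)$, and join the result to the layout of $\Gamma(D_2)$, using Proposition~\ref{prop:join} along the first coordinate both times. We obtain a layout of $\Gamma(D)$ of gauge at most $g$ that uses at most $(1-\eta)a_j+(2C_2+1)g$ values of the $j$-th coordinate. By~\eqref{eq:room}, this is at most $a_j$.
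\end{proof}

\begin{theorem}\label{thm:main}
Suppose that a link $L$ has a projection with $n\geq1$ multi-crossings of order at most $d$, and that every component passes through one of them. Then $L$ has a lattice representative in a cube of side $O(d^{1/2}n^{1/3})$. In particular, $\Rop(L)\leq2\Len(L)=O(d^{3/2}n)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:bundle}, $L=\Gamma(D)$ for a $d$-diagram with $k(D)=0$ and $m(D)\leq26n$. Apply Proposition~\ref{prop:induction} with $N=26n$ and $a_1=a_2=a_3=d^{1/2}f(N)^{1/3}$, and note that $f(N)\leq Ae^BN$.
\end{proof}

\subsection{Consequences and lower bounds}

\begin{corollary}\label{cor:linear}
Every link $L$ without split trivial components has a lattice representative in a cube of side $O(\Cr(L)^{1/3})$, and
\[
\Rop(L)=O(\Cr(L)).
\]
In particular, this holds for all non-trivial knots.
\end{corollary}
\begin{proof}
A component that meets no crossing of a diagram is split and trivial. So Theorem~\ref{thm:main} applies to a minimal diagram of $L$, with $d=2$.
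\end{proof}

\begin{corollary}\label{cor:typical}
Non-trivial alternating knots satisfy $\Rop(K)=\Theta(\Cr(K))$. Moreover, all but an exponentially small proportion of the prime knots with at most $n$ crossings have ropelength $\Theta(n)$.
\end{corollary}
\begin{proof}
The upper bounds are given by Corollary~\ref{cor:linear}. For alternating knots, $\Rop(K)=\Omega(\Cr(K))$ by~\cite{Diao}. There are $\Omega(2^n)$ prime knots with at most $n$ crossings~\cite{ES}. Up to translation there are only $O(6^{n/3})$ lattice polygons with at most $n/3$ edges, and $6^{1/3}<2$. Hence all but an exponentially small proportion of these knots satisfy $\Len(K)>n/3$. For them $\Rop(K)=\Omega(n)$, since $\Len(K)=O(\Rop(K))$.
\end{proof}

Thus Corollary~\ref{cor:linear} is optimal, both for the length and for the side of the cube. The same is true of the other two bounds.

\begin{proposition}\label{prop:sharp}
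There are knots of arbitrarily large arc index with $\Rop(K)=\Omega(\alpha(K)^{3/2})$. For all $d\geq5$ and $n\geq1$, there is a link satisfying the hypotheses of Theorem~\ref{thm:main} with $\Rop(L)=\Omega(d^{3/2}n)$.
\end{proposition}
\begin{proof}
For $p\geq2$, the torus knot $T(p,p+1)$ has crossing number $p^2-1$~\cite{Murasugi}. Its ropelength is therefore $\Omega(p^{3/2})$ by the bound $\Rop(K)=\Omega(\Cr(K)^{3/4})$ of~\cite{BS}. It has a grid diagram of size $2p+1$, and a projection with a single multi-crossing of order $2p+1$~\cite{Petal}. This proves the first claim. For the second, take the split union of $n$ copies with $p=\lfloor(d-1)/2\rfloor$. In any representative of thickness one, each component has length $\Omega(p^{3/2})$.
\end{proof}

\section{Open problems}\label{sec:open}

We have determined the order of the largest possible ropelength in terms of the crossing number and of the arc index. The following questions remain.
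\begin{itemize}
\item What is the value of $\limsup\Rop(K)/\Cr(K)$ as $\Cr(K)\to\infty$? Corollary~\ref{cor:linear} shows that it is finite, but our argument gives no realistic estimate.
\item Theorem~\ref{thm:main} charges every multi-crossing at the rate of the largest one. If the orders are $d_1,\dots,d_n$, is the ropelength $O\big(\sum_id_i^{3/2}\big)$?
\item How thin can the box be? It would be interesting to find the least order of $h(n)$ such that every knot with $n$ crossings has a lattice representative of length $O(n)$ in a slab of thickness $h(n)$.
\end{itemize}

\end{document}
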